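\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Der}{\operatorname{Der}}
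\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sym}{\operatorname{S}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\HP}{\operatorname{HP}}
\newcommand{\At}{\operatorname{At}}

\begin{document}

\title{Formality and quantization for Du Bois cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Poisson algebras, deformation quantization, cotangent complex, Poisson cohomology, Du Bois singularities}
\subjclass[2020]{primary 53D55, secondary 17B63, 13D03, 14A22}

\begin{abstract}
Let $A=\C[x_1,\dots,x_n]/I$ be a positively graded algebra that is smooth away from the origin and whose local cohomology at the origin vanishes in positive degrees. Every projective manifold has a homogeneous coordinate ring of this kind, and $A$ need not be a complete intersection or even Cohen--Macaulay. We prove that Kontsevich's formality theorem holds for $A$ in all nonnegative internal degrees: there the Hochschild complex is quasi-isomorphic, as a dg Lie algebra, to the multiderivations of a resolvent. Hence every Poisson bracket of degree $\ge0$ on $A$ can be quantized, and the graded associative deformations of $A$ are classified by its graded Poisson deformations. In particular, every projective Poisson manifold $Y$ with an ample Poisson line bundle has a noncommutative homogeneous coordinate ring, without any assumption on $H^1(Y,\cO_Y)$ or $H^2(Y,\cO_Y)$.
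\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $S=\C[x_1,\dots,x_n]$ be a polynomial algebra whose variables have \emph{internal degrees} $\deg(x_i)\ge1$. Let $I\subsetneq S$ be a homogeneous ideal, and put $A=S/I$ and $\m=A_{>0}$. A Poisson bracket on $A$ has \emph{degree $p$} if $\{A_v,A_w\}\subseteq A_{v+w+p}$. By a \emph{quantization} of a Poisson bracket we mean an associative $\C[[\hbar]]$-bilinear product on $A[[\hbar]]$, with unit $1$, of the form
\[
a\star b=ab+\sum_{j\ge1}\hbar^jm_j(a,b),\qquad m_1(a,b)-m_1(b,a)=\{a,b\}.
\]
It is \emph{homogeneous} if the bracket has degree $p$ and each $m_j$ has degree $jp$.

When $I=0$, quantizations exist by the formality theorem of Kontsevich \cite{K03}. Pridham \cite{Pridham} extended that theorem to local complete intersections. On the other hand, Mathieu \cite{Mathieu} found Poisson algebras that have no quantization. For an arbitrary Poisson ideal $I\subset S$, Herbig, Herden and Seaton \cite{HHS} lifted the bracket of $A$ to a $P_\infty$-algebra structure on a resolvent $R$ of $A$. They proposed to apply it to three problems: deformation quantization, the deformation theory of Poisson singularities, and Poisson cohomology. The obstacle is that $R$ has infinitely many variables unless $A$ is a complete intersection (see \cite{Avramov}). The formality theorem for graded manifolds \cite{CF} then no longer applies, because graphs with oriented cycles lead to divergent traces (cf.\ \cite{Shoikhet}). We address the three problems for the following class of singularities.

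\begin{definition}\label{def:DB}
We call $A$ a \emph{Du Bois cone} if $U:=\Spec(A)\setminus\{\m\}$ is nonempty, smooth and equidimensional, and
\begin{align}\label{eq:DB}
H^i_\m(A)_w=0\qquad\text{for all $i\ge0$ and all $w>0$.}
\end{align}
\end{definition}

For cones over projective manifolds, \eqref{eq:DB} is the known criterion for the vertex to be a Du Bois singularity \cite{Ma}. We use nothing beyond the definition. The section ring of a sufficiently ample line bundle on any projective manifold is a Du Bois cone.

Two dg Lie algebras are attached to $A$. Let $(R,\partial)$ be a resolvent of $S\to A$ whose variables are homogeneous of positive internal degree, and let
\[
P^k_w:=\Hom_R\bigl(\Sym^k_R(\Omega_{R|\C}[1]),R\bigr)_w
\]
be the complex of its multiderivations of \emph{arity} $k$ and internal degree $w$. The $i$th cohomology of $P^k_w$ is $\Ext_A^{i-k}(\wedge^k\mathbb L_{A|\C},A)_w$, where $\mathbb L_{A|\C}$ is the cotangent complex. We put
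\[
\fp:=\bigoplus_{w\ge0}\bigoplus_{k\ge0}P^k_w[1],\qquad
\fh:=\bigoplus_{w\ge0}\bigoplus_{k\ge0}\Hom_\C(\m^{\otimes k},A)_w[1-k].
\]
The first carries the Schouten bracket $\llbracket\:,\:\rrbracket$ and the differential $\llbracket\partial,\:\rrbracket$. The second is the nonnegative part of the normalized Hochschild complex, with the Gerstenhaber bracket. A class in $H^1(\fp)$ or $H^1(\fh)$ has a \emph{symbol}, which is a skew biderivation of $A$. For $\fp$ it is induced by the component of arity two, and for a Hochschild cocycle $m$ it is $m(a,b)-m(b,a)$. Two dg Lie algebras are \emph{quasi-isomorphic} if they are joined by a zigzag of quasi-isomorphisms. Whenever an internal degree is present, we require all maps to preserve it.

\begin{theorem}\label{thm:main}
If $A$ is a Du Bois cone, then $\fp$ and $\fh$ are quasi-isomorphic dg Lie algebras. The induced isomorphism $H^1(\fp)\cong H^1(\fh)$ preserves symbols.
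\end{theorem}

\begin{corollary}\label{cor:quant}
On a Du Bois cone, every Poisson bracket of degree $p\ge0$ has a homogeneous quantization. More generally, every Poisson bracket without components of negative degree has a quantization.
\end{corollary}

Here the bracket is not required to come from $S$. For a local Artin $\C$-algebra $\Lambda$, a \emph{graded deformation} of $A$ is a flat graded $\Lambda$-algebra $\widetilde A$ with an isomorphism $\widetilde A\otimes_\Lambda\C\cong A$. It is a \emph{graded Poisson deformation} if $\widetilde A$ is commutative and is equipped with a $\Lambda$-bilinear Poisson bracket of degree $0$ that vanishes modulo the maximal ideal of $\Lambda$.

\begin{corollary}\label{cor:def}
For a Du Bois cone, the functor of isomorphism classes of graded associative deformations is isomorphic to the functor of isomorphism classes of graded Poisson deformations.
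\end{corollary}

Suppose now that $I$ is a Poisson ideal for a bracket of degree $0$ on $S$. By \cite{HHS} there are elements $\pi^{(k)}\in P^k_0$ of cohomological degree $2$, for $k\ge2$, such that $\pi^{(2)}$ induces the bracket of $A$ and $\pi=\partial+\sum_k\pi^{(k)}$ satisfies $\llbracket\pi,\pi\rrbracket=0$. This is the structure from which the higher Koszul brackets on $\mathbb L_{A|\C}$ are obtained. We write $\HP^\bullet(A)_w$ for the cohomology of $(\prod_kP^k_w,\llbracket\pi,\:\rrbracket)$. A homogeneous quantization of a bracket of degree $0$ makes $A_\hbar:=\bigoplus_wA_w[[\hbar]]$ a graded algebra. Put $K=\C((\hbar))$ and $A_K=A_\hbar[\hbar^{-1}]$.

\begin{corollary}\label{cor:coh}
If in this situation $A$ is a Du Bois cone, there is a homogeneous quantization such that
\[
\dim_K\HH^i(A_K)_w=\dim_\C\HP^i(A)_w<\infty\qquad\text{for all $i\ge0$ and $w\ge0$.}
\]
In particular, the center of $A_K$ has the same Hilbert series as the algebra of Casimirs of $A$.
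\end{corollary}

These results have a geometric form. A \emph{Poisson line bundle} on a Poisson manifold $Y$ is a line bundle $L$ with an extension of the bracket of $\cO_Y$ to a Poisson bracket of degree $0$ on $\bigoplus_{w\in\Z}L^w$ (see \cite{Polishchuk}).

\begin{corollary}\label{cor:polarized}
Let $Y$ be a connected projective Poisson manifold with an ample Poisson line bundle $L$. Choose $N\ge1$ such that $L^N\otimes\omega_Y^{-1}$ is ample. Then $A=\bigoplus_{w\ge0}H^0(Y,L^{Nw})$ has a homogeneous quantization. The algebra $A_K$ is a noetherian domain with the Hilbert series of $A$, and it is Koszul for $N\gg0$.
\end{corollary}

The correspondence between noncommutative graded algebras and Poisson brackets was studied for projective spaces by Bondal \cite{Bondal}. For a general smooth variety, formality produces only a twisted quantization, that is, a stack of algebroids. Kontsevich \cite{K01} and Yekutieli \cite{Yekutieli} obtain algebras under vanishing hypotheses on the cohomology of $\cO_Y$. Our proof replaces these hypotheses by the surjectivity of $H^\bullet(Y,\C)\to H^\bullet(Y,\cO_Y)$. In the symplectic case this surjectivity was used for the same purpose by Nest and Tsygan \cite{NT} and by Bezrukavnikov and Kaledin \cite{BK}. Here it is applied to the dg Lie algebras themselves, starting from the formality theorem of Calaque and Van den Bergh \cite{CVdB}. The idea of comparing deformations of a cone with those of its base is classical; see \cite{Pinkham}, and \cite{DL} for a noncommutative version.

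We do not solve the quantization problem for all singular Poisson algebras. Nothing is claimed for brackets of negative degree or for nonisolated singularities.

Section \ref{sec:cones} lists examples of Du Bois cones. Section \ref{sec:manifolds} contains the Hodge-theoretic step, and shows that every projective Poisson manifold can be quantized by a sheaf of algebras. In Section \ref{sec:resolvent} we prove that $\fp$ and $\fh$ can be computed on $U$; this is where \eqref{eq:DB} enters. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:proofs}, and Section \ref{sec:samples} works out two families of examples. Standard facts on derived sections of sheaves of dg Lie algebras are collected in Appendix \ref{ap:sections}.

\section{Examples of Du Bois cones}\label{sec:cones}

Put $Y=\Proj(A)$. By the exact sequence of local cohomology, \eqref{eq:DB} says that
\begin{align}\label{eq:DB2}
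A_w\xrightarrow{\ \sim\ }H^0(Y,\cO_Y(w))\quad\text{and}\quad H^i(Y,\cO_Y(w))=0\qquad\text{for $i>0$ and $w>0$.}
\end{align}
In particular, a Du Bois cone embeds in $H^0(U,\cO_U)$. The variety $Y$ has at worst quotient singularities, since it is covered by the quotients of the smooth varieties $\{x_i=1\}\subset U$ by cyclic groups.

\subsection{Section rings}\label{subsec:section}
Let $Y$ be a connected projective manifold and let $M$ be an ample line bundle such that $M\otimes\omega_Y^{-1}$ is ample. For $A=\bigoplus_{w\ge0}H^0(Y,M^w)$ the variety $U$ is a principal $\C^\times$-bundle over $Y$, and \eqref{eq:DB2} holds by Kodaira vanishing. Thus $A$ is a Du Bois cone. We have $H^{i+1}_\m(A)_0=H^i(Y,\cO_Y)$ for $i\ge1$. If one of these groups is nonzero, the singularity is not rational. If this happens for some $i<\dim Y$, then $A$ is not Cohen--Macaulay.

\subsection{Cohen--Macaulay algebras}
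A Cohen--Macaulay graded algebra of positive dimension with an isolated singularity is a Du Bois cone exactly when its $a$-invariant is at most $0$. An example is the algebra defined by the $2\times2$-minors of a generic matrix.

\section{Projective manifolds and the constants}\label{sec:manifolds}

Let $\cR$ be a sheaf of commutative $\C$-algebras on a site, and let $\cL$ be a Lie algebroid over $\cR$ that is locally free of finite constant rank. We write $\cT=\wedge_\cR\cL[1]$ for the sheaf of polyvector fields. We write $\cD$ for the sheaf of normalized $\cL$-polydifferential operators, with arity $k$ placed in degree $k-1$. Normalized means that the operator vanishes as soon as one argument is $1$; this dg Lie subalgebra is quasi-isomorphic to the sheaf of all polydifferential operators. In both $\cT$ and $\cD$ the part of arity zero is $\cR[1]$. It is a direct summand of the underlying complex, and its subsheaf of constants $\C[1]$ is central.

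\begin{theorem}[Calaque and Van den Bergh \cite{CVdB}]\label{thm:CVdB}
The sheaves of dg Lie algebras $\cT$ and $\cD$ are quasi-isomorphic. The underlying isomorphism in the derived category is contraction with $\operatorname{td}(\cL)^{1/2}$, followed by the Hochschild--Kostant--Rosenberg map.
\end{theorem}

We use two consequences of the formula. The isomorphism is the identity on the summand $\cR[1]$, and on cohomology sheaves it is the Hochschild--Kostant--Rosenberg (HKR) map. We fix signs so that the HKR map preserves symbols. This is possible because multiplication by $(-1)^{k-1}$ in arity $k$ is an automorphism of $\cT$.

The theorem does not assert that the parts of positive arity correspond to each other. The next lemma shows how to discard the functions after taking derived sections.

\begin{lemma}\label{lem:constants}
Let $Y$ be a projective variety with quotient singularities. Let $\cE_1,\cE_2$ be sheaves of dg Lie algebras on $Y^\an$, possibly with an internal degree. Suppose that as complexes
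\[
\cE_j=\cE_j^+\oplus\cO_{Y^\an}[1]\qquad(j=1,2),
\]
where $\cE_j^+$ is a dg Lie subalgebra, the second summand has internal degree $0$, and $\C[1]$ is central. Suppose that $\cE_1$ and $\cE_2$ are quasi-isomorphic, and that the induced isomorphism $\Phi$ of hypercohomology is the identity on $H^\bullet(Y^\an,\cO)[1]$. Then $\RG(\cE_1^+)$ and $\RG(\cE_2^+)$ are quasi-isomorphic dg Lie algebras. On cohomology the isomorphism is the restriction of $\Phi$, followed by the projection along $H^\bullet(Y^\an,\cO)[1]$.
\end{lemma}

\begin{proof}
By Hodge theory for projective $V$-manifolds \cite{Steenbrink}, the map $H^\bullet(Y^\an,\C)\to H^\bullet(Y^\an,\cO)$ is surjective. Choose a graded space of cocycles $V\subseteq\RG(\C[1])$ that maps isomorphically onto $H^\bullet(Y^\an,\cO)[1]$. Regard $V$ as an abelian dg Lie algebra of internal degree $0$. Its image in $\RG(\cE_j)$ is central. Hence addition defines a morphism of dg Lie algebras
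\[
\RG(\cE_j^+)\times V\longrightarrow\RG(\cE_j),
\]
which is a quasi-isomorphism by the choice of $V$. In the homotopy category of dg Lie algebras, consider the composition
\begin{align}\label{eq:composite}
\RG(\cE_1^+)\longrightarrow\RG(\cE_1)\simeq\RG(\cE_2)\simeq\RG(\cE_2^+)\times V\longrightarrow\RG(\cE_2^+).
\end{align}
It induces on cohomology the map in the statement. The isomorphism $\Phi$ maps $H^\bullet(Y^\an,\cO)[1]$ onto itself, so it induces an isomorphism of the quotients by this subspace. Therefore \eqref{eq:composite} is bijective on cohomology, and so it is an isomorphism in the homotopy category.
\end{proof}

The following application needs no polarization.

\begin{theorem}\label{thm:sheaf}
Let $Y$ be a projective manifold. Let $\cT^+$ and $\cD^+$ be the sheaves of algebraic polyvector fields and normalized polydifferential operators of positive arity. For a finite affine cover of $Y$, the dg Lie algebras $\Th(\cT^+)$ and $\Th(\cD^+)$ are quasi-isomorphic. Every Poisson bracket on $Y$ has a quantization by a Zariski sheaf of associative algebras.
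\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:CVdB} to the tangent sheaf of $Y^\an$, and then apply Lemmas \ref{lem:constants} and \ref{lem:GAGA}. This gives the first assertion, and the isomorphism on $H^1$ preserves symbols. A Poisson bivector $\beta$ defines a Maurer--Cartan element $\hbar\beta$ of $\hbar\Th(\cT^+)[[\hbar]]$. We transport it to $\hbar\Th(\cD^+)[[\hbar]]$. Since $\cD^+$ is concentrated in degrees $\ge0$, the descent theorem of Appendix \ref{ap:sections} applies. It yields star products on the members of the cover, and isomorphisms on the overlaps that satisfy the cocycle condition. The commutator is $\hbar\beta$ modulo $\hbar^2$ because symbols are preserved.
\end{proof}

\section{The resolvent and the punctured cone}\label{sec:resolvent}

From now on $A$ is a Du Bois cone and $Y=\Proj(A)$. For a nonempty subset $\sigma\subseteq\{1,\dots,n\}$ and an $S$-module $M$, let $M_\sigma$ be the localization of $M$ at $\prod_{i\in\sigma}x_i$. The algebras $A_\sigma$ are smooth (or zero). The \v Cech complex $\check C$ and the Thom--Sullivan complex $\Th$ refer to the cover of $Y$ by the sets $\{x_i\ne0\}$. By \eqref{eq:DB2}, and since $R\to A$ is a quasi-isomorphism,
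\begin{align}\label{eq:cech}
A\to\check C(A_\sigma)\quad\text{and}\quad R\to\check C(R_\sigma)\quad\text{are quasi-isomorphisms in internal degrees $>0$.}
\end{align}

Let $\cT$ and $\cD$ be the Zariski sheaves on $Y$ whose sections over the open set indexed by $\sigma$ are the polyvector fields and the normalized polydifferential operators of $A_\sigma$. They are graded by the internal degree $w\in\Z$. For any of our complexes, a superscript $+$ denotes the part where
\[
w\ge0\quad\text{and}\quad k+w>0,
\]
with $k$ the arity. Thus we keep the nonnegative internal degrees and omit only the component $k=w=0$. In each of our dg Lie algebras this part is a subalgebra. Indeed, a bracket has arity zero only if one of its arguments does, and that argument has positive internal degree. Since $R_0=A_0=\C$ and the constants are central, we have
\begin{align}\label{eq:plus}
\fp=\fp^+\times\C[1],\qquad\fh=\fh^+\times\C[1].
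\end{align}

\begin{proposition}\label{prop:p}
The dg Lie algebras $\fp^+$ and $\Th(\cT^+)$ are quasi-isomorphic, compatibly with symbols.
\end{proposition}

\begin{proof}
The module $F^k:=\Sym^k_R(\Omega_{R|\C}[1])$ is semifree over $R$, so $\Hom_R(F^k,\:\cdot\:)_w$ preserves surjections and quasi-isomorphisms. Moreover, $F^k$ is concentrated in internal degrees $\ge k$. If $k+w>0$, it follows that
\[
\Hom_R(F^k,M)_w=\Hom_R(F^k,M_{>0})_w
\]
for every graded dg $R$-module $M$. This complex is therefore acyclic whenever $M_{>0}$ is acyclic.

Let $\fp_\sigma=\bigoplus_{k,w}\Hom_R(F^k,R_\sigma)_w[1]$ be the dg Lie algebra of multiderivations of $R_\sigma$. Multiderivations extend uniquely to localizations, which gives a morphism of dg Lie algebras $\fp^+\to\Th(\fp_\sigma^+)$. Its composition with integration is induced by $R\to\check C(R_\sigma)$. Applying the previous paragraph to the cone of this map and using \eqref{eq:cech}, we see that $\fp^+\to\Th(\fp_\sigma^+)$ is a quasi-isomorphism.

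Let $\mathfrak a_\sigma$ be the kernel of $R_\sigma\to A_\sigma$. Let $\mathfrak q_\sigma\subseteq\fp_\sigma$ consist of the multiderivations whose value lies in $\mathfrak a_\sigma$ whenever one of the arguments does; in arity zero there is no condition. This is a dg Lie subalgebra. Its elements descend to $A_\sigma$, and the resulting map $\mathfrak q_\sigma\to\wedge\Der(A_\sigma)[1]$ is a morphism of dg Lie algebras. In arity $k$ and internal degree $w$, the complex $\mathfrak q_\sigma[-1]$ is the fiber product of
\[
\Hom_R(F^k,R_\sigma)_w\longrightarrow\Hom_R(F^k,A_\sigma)_w\longleftarrow\bigl(\wedge^k\Der(A_\sigma)\bigr)_w[-k].
\]
The left arrow is a surjective quasi-isomorphism. The right arrow is a quasi-isomorphism too: as $A_\sigma$ is smooth, the map $A_\sigma\otimes_R\Omega_{R|\C}\to\Omega_{A_\sigma|\C}$ is a homotopy equivalence, and so are its symmetric powers after a shift. Hence both projections from the fiber product are quasi-isomorphisms. They are natural in $\sigma$, so we obtain quasi-isomorphisms of dg Lie algebras
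\[
\fp^+\longrightarrow\Th(\fp_\sigma^+)\longleftarrow\Th(\mathfrak q_\sigma^+)\longrightarrow\Th(\cT^+).
\]
They preserve the biderivation that a class induces on each $A[x_i^{-1}]$. These biderivations determine the symbol, because $A$ embeds in $H^0(U,\cO_U)$.
\end{proof}

Hochschild cochains do not extend to localizations, so for $\fh$ we construct a map in the opposite direction.

\begin{proposition}\label{prop:h}
The dg Lie algebras $\fh^+$ and $\Th(\cD^+)$ are quasi-isomorphic, compatibly with symbols.
\end{proposition}

\begin{proof}
For a nonunital dg algebra $E$ and a dg bimodule $M$, both with an internal degree, consider the Hochschild complex
\[
C(E,M):=\bigoplus_{w\ge0}\prod_{k\ge0}\Hom_\C\bigl(E[1]^{\otimes k},M[1]\bigr)_w .
\]
The complex $C(E):=C(E,E)$ is a dg Lie algebra, and $C(\m)=\fh^+$. The construction takes quasi-isomorphisms in $E$ or in $M$ to quasi-isomorphisms. To see this, fix $w$ and filter by arity. The filtration is complete, and on its graded pieces the claim follows from the K\"unneth formula.

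Now take $E:=\Th(A_\sigma)_{>0}$. By \eqref{eq:cech}, the inclusion $\m\subseteq E$ is a quasi-isomorphism. Let $C'\subseteq C(E)$ be the dg Lie subalgebra of cochains that map $\m^{\otimes k}$ into $\m$ for all $k\ge0$. It is the fiber product of
\[
C(E)\longrightarrow C(\m,E)\longleftarrow C(\m).
\]
Both arrows are quasi-isomorphisms and the left one is surjective. Hence $C(E)\leftarrow C'\to C(\m)$ are quasi-isomorphisms of dg Lie algebras.

An element of $\Th(\cD^+)$ is a compatible family of polydifferential operators on the $A_\sigma$, with coefficients in the differential forms on the simplices. It acts on $\Th(A_\sigma)$, multilinearly over these forms. By the condition on degrees, it takes arguments in $E$ to values in $E$. This defines a morphism of dg Lie algebras
\[
\rho:\Th(\cD^+)\longrightarrow C(E).
\]
It remains to show that $\rho$ is a quasi-isomorphism.

Integration is an $A$-linear quasi-isomorphism $E\to\check C(A_\sigma)_{>0}$. Together with restriction to $\m$ it gives a quasi-isomorphism
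\[
C(E)\longrightarrow C\bigl(\m,\check C(A_\sigma)_{>0}\bigr)=\check C\bigl(C(\m,A_\sigma)^+\bigr).
\]
The equality holds because a cochain with $k+w>0$ automatically has values of positive internal degree. The composition of this map with $\rho$ is integration $\Th(\cD^+)\to\check C(\cD^+)$, followed by the map of \v Cech complexes that restricts an operator on $A_\sigma$ to arguments in $\m$. So it suffices to show that this restriction is a quasi-isomorphism for each $\sigma$.

The complex $C(\m,A_\sigma)_w$ is the normalized Hochschild complex of $A$ with coefficients in $A_\sigma$, in internal degree $w$. By flatness of localization and the HKR theorem, its cohomology in arity $k$ is
\[
\Ext^k_{A\otimes A}(A,A_\sigma)_w=\Ext^k_{A_\sigma\otimes A_\sigma}(A_\sigma,A_\sigma)_w=\bigl(\wedge^k\Der(A_\sigma)\bigr)_w .
\]
The classes are represented by antisymmetrized products of derivations. The same representatives give the cohomology of the polydifferential operators of $A_\sigma$, so restriction is a quasi-isomorphism. Arity zero is a direct summand of both complexes, so this remains true when the component $k=w=0$ is omitted.

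All the maps above commute with the projections to $C(\m,A[x_i^{-1}])$. Hence they preserve symbols.
\end{proof}

\section{The formality theorem and its corollaries}\label{sec:proofs}

Theorem \ref{thm:CVdB} does not mention gradings. We recover the internal degree from an automorphism, as follows. If $\cE=\bigoplus_{w\in\Z}\cE_w$ is a sheaf of dg Lie algebras with an internal degree, let $\theta$ be the automorphism that acts by $2^w$ on $\cE_w$.

\begin{lemma}\label{lem:grading}
Suppose that two such sheaves $\cE$ and $\cE'$ are joined by a zigzag of quasi-isomorphisms of sheaves of dg Lie algebras with an automorphism, the intermediate terms not necessarily graded. Then $\cE_{\ge0}$ and $\cE'_{\ge0}$ are quasi-isomorphic with their internal degree. The isomorphism on the hypercohomology of each $\cE_w$ is the restriction of the given one.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be any sheaf of dg Lie algebras with an automorphism $\theta$. For $w\ge0$ put
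\[
\mathcal F^\#_w:=\bigl\{a(t,s)\in\mathcal F\otimes\C[t]\otimes\C[s,ds]\;\big|\;a(t,1)=2^{-w}\theta\,a(t+1,0)\bigr\}.
\]
Here $t$ is a variable of degree $0$ killed by the differential, and evaluation in $s$ sets $ds=0$. The pointwise bracket makes $\mathcal F^\#=\bigoplus_{w\ge0}\mathcal F^\#_w$ a sheaf of dg Lie algebras with internal degree $w$. Let $\tau$ be the shift $t\mapsto t+1$. The complex $\mathcal F^\#_w$ is naturally quasi-isomorphic to the homotopy fiber of the endomorphism $1-2^{-w}\theta\tau$ of $\mathcal F\otimes\C[t]$. Hence $\mathcal F\mapsto\mathcal F^\#$ preserves quasi-isomorphisms.

On $\cE_v\otimes\C[t]$ this endomorphism is $1-2^{v-w}\tau$. It is bijective for $v\ne w$, since $\tau$ is locally unipotent. For $v=w$ it is surjective with kernel $\cE_w$. So the inclusion $\cE_{\ge0}\to\cE^\#$ of the elements independent of $t$ and $s$ is a quasi-isomorphism, and likewise for $\cE'$. Applying $\#$ to the zigzag proves the first assertion. The second holds because the natural chain map $a\mapsto a(0,0)$ from $\cE^\#_w$ to $\cE$ restricts to the inclusion of the direct summand $\cE_w$.
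\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $q:U^\an\to Y^\an$ be the projection. For $w\in\Z$, let $\cR_w$ and $\cL_w$ be the sheaves on $Y^\an$ that assign to $W$ the holomorphic functions and the holomorphic vector fields on $q^{-1}(W)$ that are homogeneous of degree $w$. Then $\cL=\bigoplus_w\cL_w$ is a Lie algebroid over $\cR=\bigoplus_w\cR_w$. It is locally free of rank $\dim U$. Indeed, at any point of $U$ we can choose a basis of the tangent space consisting of values of homogeneous derivations of some $A[x_i^{-1}]$. These derivations form a frame on a $\C^\times$-invariant neighborhood, and a homogeneous vector field has homogeneous coefficients in this frame. The polyvector fields and the normalized polydifferential operators of $(\cR,\cL)$ are the analytifications $\cT^\an$ and $\cD^\an$ of the sheaves of Section \ref{sec:resolvent}.

The automorphism $\theta$ acts on the pair $(\cR,\cL)$. Sheaves on $Y^\an$ with an automorphism are the sheaves on a site, namely the product of the site of open subsets with the one-object groupoid of the group $\Z$. Local freeness on this site is tested after forgetting the automorphism. Theorem \ref{thm:CVdB} therefore joins $\cT^\an$ and $\cD^\an$ by a zigzag compatible with $\theta$. By Lemma \ref{lem:grading}, the sheaves
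\[
\cT^\an_{\ge0}=(\cT^\an)^+\oplus\cO_{Y^\an}[1]\quad\text{and}\quad\cD^\an_{\ge0}=(\cD^\an)^+\oplus\cO_{Y^\an}[1]
\]
are quasi-isomorphic with their internal degree, and the induced map is the identity on $H^\bullet(Y^\an,\cO)[1]$. So Lemma \ref{lem:constants} applies. Combining it with Lemma \ref{lem:GAGA} and Propositions \ref{prop:p} and \ref{prop:h}, we obtain
\begin{align}\label{eq:chain}
\fp^+\simeq\Th(\cT^+)\simeq\RG\bigl((\cT^\an)^+\bigr)\simeq\RG\bigl((\cD^\an)^+\bigr)\simeq\Th(\cD^+)\simeq\fh^+ .
\end{align}
By \eqref{eq:plus}, it follows that $\fp\simeq\fh$.

The symbol of a hypercohomology class of degree $1$ is its image in the global sections of the first cohomology sheaf. On that sheaf the isomorphism of Theorem \ref{thm:CVdB} is the HKR map. The classes discarded by the projection in Lemma \ref{lem:constants} have symbol zero. Hence the middle step of \eqref{eq:chain} preserves symbols, as do the others.
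\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quant}]
The bracket restricts to a Poisson bivector $\beta$ on $U$. It is a global section of $\cT^+$, and so a closed element of $\Th(\cT^+)$ with $\llbracket\beta,\beta\rrbracket=0$. By \eqref{eq:chain} there is an $L_\infty$-quasi-isomorphism $(\mathcal U_j)_{j\ge1}$ from $\Th(\cT^+)$ to $\fh^+$ that preserves internal degrees and symbols. Put $m_j=\mathcal U_j(\beta,\dots,\beta)/j!$. Then $\sum_j\hbar^jm_j$ is a Maurer--Cartan element, so it defines an associative product with unit $1$. The symbol of $m_1$ is $\beta$. If $\beta$ has degree $p$, then $m_j$ has degree $jp$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:def}]
By \eqref{eq:chain}, the dg Lie algebras $\fh^+_0$ and $\Th(\cT^+_0)$ have isomorphic deformation functors. That of $\fh^+_0$ classifies graded associative deformations of $A$.

The sheaf $\cT^+_0$ consists of the polyvector fields of internal degree $0$ and positive arity. It is concentrated in cohomological degrees $\ge0$, so the descent theorem applies. Every graded commutative deformation of the smooth algebra $A_\sigma$ is trivial. Hence the functor of $\Th(\cT^+_0)$ classifies the flat deformations $\widetilde\cR$ of the sheaf of graded commutative algebras $\bigoplus_{w\in\Z}\cO_Y(w)$, equipped with a Poisson bracket of degree $0$ that vanishes modulo the maximal ideal of $\Lambda$.

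Such a sheaf gives the Poisson algebra $\widetilde A=\Lambda\oplus\bigoplus_{w>0}H^0(Y,\widetilde\cR_w)$. By \eqref{eq:DB2} and base change, $\widetilde A$ is flat over $\Lambda$ and reduces to $A$. Conversely, a graded Poisson deformation of $A$ localizes to such a sheaf. The natural maps that compare the two compositions with the identity are maps of flat $\Lambda$-modules, and they are isomorphisms modulo the maximal ideal. So they are isomorphisms.
\end{proof}

For the last two corollaries we record some elementary properties of $A_K$.

\begin{lemma}\label{lem:ring}
For a homogeneous quantization of a bracket of degree $0$, all homogeneous one-sided ideals of $A_\hbar$ and of $A_\hbar\otimes_{\C[[\hbar]]}A_\hbar^{\mathrm{op}}$ are finitely generated. The algebra $A_K$ is noetherian. If $A$ is a domain, or Koszul, then so is $A_K$.
\end{lemma}

\begin{proof}
The associated graded rings for the $\hbar$-adic filtration are $A[\hbar]$ and $(A\otimes A)[\hbar]$, which are noetherian. Each homogeneous component is $\hbar$-adically complete. So homogeneous elements of an ideal whose leading terms generate its associated graded ideal generate the ideal itself. Thus $A_K$ satisfies the ascending chain condition on homogeneous one-sided ideals. As it is nonnegatively graded, it is noetherian. The assertion on domains follows by taking leading terms. In each internal degree, the normalized bar complex of $A_\hbar$ is a finite complex of finite free $\C[[\hbar]]$-modules. Hence $\dim_K\operatorname{Tor}^{A_K}_i(K,K)_w\le\dim_\C\operatorname{Tor}^A_i(\C,\C)_w$, which gives the assertion on Koszul algebras.
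\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:coh}]
The Schouten bracket is homogeneous for the grading by $k-1$. Therefore $\pi_\hbar=\sum_{k\ge2}\hbar^{k-1}\pi^{(k)}$ is a Maurer--Cartan element of $\hbar\fp_0[[\hbar]]$. Its image under an $L_\infty$-quasi-isomorphism $\fp\to\fh$ from Theorem \ref{thm:main} is a homogeneous quantization. Twisting by these elements gives, for each $w\ge0$, a quasi-isomorphism
\[
\bigl(\fp_w[[\hbar]],\llbracket\partial+\pi_\hbar,\:\rrbracket\bigr)\longrightarrow\bigl(\fh_w[[\hbar]],d_\star\bigr),
\]
where $d_\star$ is the Hochschild differential of $\star$. In the rest of the proof we undo the shift $[1]$.

The target computes the Hochschild cohomology of $A_\hbar$ over $\C[[\hbar]]$ in internal degree $w$. By Lemma \ref{lem:ring}, $A_\hbar$ has a resolution by finitely generated free graded bimodules. So after inverting $\hbar$ the cohomology of the target is $\HH^\bullet(A_K)_w$.

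For the source, fix $i$. The cohomology of $P^k_w$ lies in degrees $\ge k$. By $\hbar$-adic completeness, the subcomplex of arities $k>i+1$ has no cohomology in degrees $\le i+1$. We may therefore compute $H^i$ on the quotient by this subcomplex. The same holds for $(\prod_kP^k_w,\llbracket\pi,\:\rrbracket)$, by completeness of the filtration by arity. On the quotients, after inverting $\hbar$, multiplication by $\hbar^k$ in arity $k$ conjugates $\llbracket\pi,\:\rrbracket$ into $\llbracket\partial+\pi_\hbar,\:\rrbracket$. Hence $\HH^i(A_K)_w\cong\HP^i(A)_w((\hbar))$.

Finally, $\cT_w$ is a bounded complex of coherent sheaves on $Y$. By Proposition \ref{prop:p}, the cohomology of each $P^k_w$ is finite-dimensional. So $\HP^i(A)_w$ is finite-dimensional.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:polarized}]
The algebra $A$ is a Du Bois cone by Subsection \ref{subsec:section}. It is a domain and carries a Poisson bracket of degree $0$. For $N\gg0$ it is Koszul \cite{Backelin}. Now apply Corollary \ref{cor:quant} and Lemma \ref{lem:ring}.
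\end{proof}

\section{Sample calculations}\label{sec:samples}

Let $A$ be the section ring of a pair $(Y,M)$ as in Subsection \ref{subsec:section}, with $\dim Y\ge1$. The vector fields of degree $0$ on $U$ form the Atiyah algebroid $\At$ of $M$. It is the extension $0\to\cO_Y\to\At\to T_Y\to0$ with class $c_1(M)$, and $1\in\cO_Y$ maps to the Euler field $\mathsf E$. By \eqref{eq:chain},
\begin{align}\label{eq:HH}
\HH^i(A)_w\cong\bigoplus_{k=1}^{i}H^{i-k}\bigl(Y,\wedge^k\At\otimes M^w\bigr)\qquad\text{for $i\ge1$ and $w\ge0$.}
\end{align}
Up to isomorphism, the bundle $\At$ does not change when $M$ is replaced by a positive power. So after passing to a high power we have $H^0(Y,\wedge^2\At\otimes M^w)=0$ for all $w<0$. Corollary \ref{cor:quant} then quantizes \emph{every} Poisson bracket on $A$.

\subsection{Cones over abelian varieties}
Let $Y$ be an abelian variety of dimension $g$ and let $M$ be any ample line bundle. For $g\ge2$ the algebra $A$ is not Cohen--Macaulay. Put $\mathfrak t=H^0(Y,T_Y)$. Contraction with $c_1(M)$ identifies $\mathfrak t$ with $H^1(Y,\cO_Y)$. Under this identification the connecting map $H^1(T_Y)\to H^2(\cO_Y)$ is the projection $\mathfrak t\otimes\mathfrak t\to\wedge^2\mathfrak t$. The connecting map $H^0(\wedge^2T_Y)\to H^1(T_Y)$ of the sequence $0\to T_Y\to\wedge^2\At\to\wedge^2T_Y\to0$ is the inclusion $\wedge^2\mathfrak t\to\mathfrak t\otimes\mathfrak t$. Thus \eqref{eq:HH} gives
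\[
\HH^2(A)_0\cong\Sym^2\mathfrak t\oplus(\mathsf E\wedge\mathfrak t).
\]
Deformations of the pair $(Y,M)$ are unobstructed. On each of them the global vector fields $v$ form a free module of rank $g$. The bivectors of degree $0$ are the $\mathsf E\wedge v$, and all of them are Poisson. By Corollary \ref{cor:def}, the graded associative deformations of $A$ are unobstructed and depend on $g(g+3)/2$ parameters. This agrees with the number of parameters of the twisted homogeneous coordinate rings \cite{AVdB} built from a polarized abelian variety and a translation.

\subsection{Prescribed cohomology of the structure sheaf}
A Poisson polarization does not force the vanishing hypotheses of \cite{K01,Yekutieli}, even when the bracket on $Y$ is nonzero. Let $B$ be any connected projective manifold of positive dimension, let $H$ be an ample line bundle on it, and let $\widehat B\to B$ be the corresponding principal $\C^\times$-bundle. Fix $e\gg0$ and put
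\[
A_w=H^0\bigl(B,\Sym^w(\cO_B\oplus\At_H)\otimes H^{ew}\bigr).
\]
This is the space of functions on $T^*\widehat B\times\C$ that have weight $ew$ for $\C^\times$ and total degree $w$ in the momenta and the coordinate $t$ of $\C$. The canonical bracket multiplied by $t$ has degree $0$ for this grading. The variety $Y=\Proj(A)$ is a projective bundle over $B$ with an ample Poisson line bundle, and $H^\bullet(Y,\cO_Y)=H^\bullet(B,\cO_B)$. This particular bracket can be quantized by differential operators on $\widehat B$. After passing to a Veronese subring, Corollaries \ref{cor:quant} and \ref{cor:def} apply to all brackets of degree $0$ on the cone, whether or not such a description is available.

\appendix
\section{Derived sections of dg Lie algebras}\label{ap:sections}

Let $(W_i)$ be a finite open cover of a space, with intersections $W_\sigma$, and let $\cE$ be a presheaf of complexes. The \emph{Thom--Sullivan complex} $\Th(\cE)$ consists of the families in $\prod_\sigma\Omega(\Delta^\sigma)\otimes\cE(W_\sigma)$ that are compatible with restriction to faces. Here $\Omega(\Delta^\sigma)$ is the algebra of polynomial differential forms on the simplex with vertex set $\sigma$. The functor $\Th$ takes dg Lie algebras to dg Lie algebras, and dg algebras to dg algebras. Integration over the simplices is a natural quasi-isomorphism from $\Th(\cE)$ to the alternating \v Cech complex $\check C(\cE)$; see \cite{Navarro}.

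For a sheaf of dg Lie algebras $\cE$ on $Y^\an$, the same totalization can be applied to the cosimplicial Godement resolution. It gives a presheaf $W\mapsto\RG(W,\cE)$ of dg Lie algebras, which is functorial in $\cE$ and receives a map from $\cE$. Since $Y^\an$ has finite cohomological dimension, it computes hypercohomology even for unbounded complexes \cite{RR}. By construction, a central subsheaf has central image. We abbreviate $\RG(\cE)=\RG(Y^\an,\cE)$, and we apply the construction separately in each internal degree.

\begin{lemma}\label{lem:GAGA}
Let $\cE$ be one of the sheaves $\cT^+$ and $\cD^+$ of Theorem \ref{thm:sheaf} or of Section \ref{sec:resolvent}, and let the cover be affine. Then $\Th(\cE)$ and $\RG(\cE^\an)$ are quasi-isomorphic dg Lie algebras, compatibly with symbols.
\end{lemma}

\begin{proof}
Consider the natural morphisms of dg Lie algebras
\[
\Th(\cE)\longrightarrow\Th\bigl(\RG(W_\sigma^\an,\cE^\an)\bigr)\longleftarrow\RG(\cE^\an).
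\]
The right one is a quasi-isomorphism by Mayer--Vietoris. The left one induces the comparison map from algebraic to analytic hypercohomology. In each internal degree, $\cE$ is a bounded below complex whose terms are increasing unions of coherent sheaves. Cohomology commutes with such unions on the noetherian space $Y$ and on the compact space $Y^\an$. So the comparison map is bijective by GAGA. Both maps commute with restriction to the members of the cover, and hence preserve symbols.
\end{proof}

We use the following facts on Maurer--Cartan elements. A zigzag of quasi-isomorphisms of dg Lie algebras can be replaced by one $L_\infty$-quasi-isomorphism with the same effect on cohomology, and this can be done compatibly with an internal degree. An $L_\infty$-quasi-isomorphism induces an isomorphism of deformation functors. It remains a quasi-isomorphism after twisting by a Maurer--Cartan element over $\hbar\C[[\hbar]]$; see \cite[Section 4]{K03}.

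Finally, we need the \emph{descent theorem} \cite{Hinich} (see \cite{FIM} for the alternating version). If $\cE$ is concentrated in degrees $\ge0$, then Maurer--Cartan elements of $\Th(\cE)$ over a local Artin algebra correspond naturally, up to equivalence, to descent data. A descent datum consists of Maurer--Cartan elements on the $W_i$ and gauge transformations between them on the double intersections, subject to the cocycle condition on the triple intersections.

\end{document}
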